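\documentclass[oneside,12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\h}{\mathsf h}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Entropy geometry and smooth superrigidity]
{Entropy geometry and smooth superrigidity for $\SL_n(\ZZ[1/p])$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every smooth action of $\SL_n(\ZZ[1/p])$, $n\ge3$, on a closed manifold
of any dimension comes from a smooth action of the universal cover of
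$\SL_n(\RR)$, up to a commuting finite action. The proof separates
$p$-adic from real directions using an Abramov--Rokhlin formula for the
entropy carried by a single Lyapunov direction.
\end{abstract}

\maketitle

By Margulis' superrigidity theorem~\cite{Mar}, a real linear
representation of $\SL_n(\ZZ[1/p])$ agrees on a subgroup of finite index
with a representation of $\SL_n(\RR)$. The basic problem of the Zimmer
program~\cite{F} is to decide how far such statements extend from linear
representations to smooth actions on closed manifolds. We solve it for
these groups when $n\ge3$. The dimension is unrestricted, and no
invariant volume, geometric structure or hyperbolicity is assumed.

\medskip
\noindent{\bf Theorem~\ref{main}.}
{\it Let $F$ be a number field, and let $\Lambda\subset F$ be a ring
containing the integers of $F$ and the inverse of some prime number. For
$n\ge3$ let $\widetilde G$ be the universal cover of
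$\SL_n(F\otimes\RR)$, and let $\widetilde\Gamma$ be the preimage of
$\SL_n(\Lambda)$. If $\rho$ is an action of $\SL_n(\Lambda)$ by
$C^\infty$ diffeomorphisms of a closed manifold, then
$$
\rho(\gamma)=\sigma(\tilde\gamma)\tau(\tilde\gamma),
$$
where $\sigma$ is a smooth action of $\widetilde G$ and $\tau$ is an
action of $\widetilde\Gamma$ with finite image that commutes with
$\sigma$.}

\medskip
\noindent{\bf Corollary~\ref{rational}.}
{\it For $n\ge3$, every action of $\SL_n(\QQ)$ by $C^\infty$
diffeomorphisms of a closed manifold extends to a smooth action of
$\SL_n(\RR)$.}
\medskip

Some prime must be inverted, as the action of $\SL_n(\ZZ)$ on the torus
shows. We do not treat $n=2$ or finite differentiability.

The earlier results known to us restrict either the dimension or the
action. Actions of $S$-arithmetic groups on the circle were studied
in~\cite{WZ}. Brown, Fisher and Hurtado~\cite{BFH1,BFH2} proved
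finiteness of low-dimensional actions of real lattices, and Gonen
Cohen~\cite{GC} obtained such results for lattices in $p$-adic and
$S$-arithmetic groups. For real lattices there are classifications near
the critical dimension~\cite{BRW3,RW1}, and results on analytic actions
with an ergodic volume~\cite{RW2}. Volume-preserving actions of $p$-adic
lattices are shown to be isometric in~\cite{T}.

Our starting point is the method used by Einsiedler and Ward~\cite{EW}
to prove disjointness of algebraic $\ZZ^d$-actions. They divide the
entropy of a joining among directions and prove an Abramov--Rokhlin
formula in each direction separately. A direction present in one system
and absent from the other then forces translation invariance. Here the
two systems are a solenoid and the manifold. In high dimension no
direction need be absent, so we use the fact that a shared direction is
$p$-adic in one system and real in the other.

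Several other ideas are borrowed. The link between product structure and
commutators is due to Einsiedler and Katok~\cite{EK}, and was applied to
joinings in~\cite{EL}. Entropy formulas for coarse Lyapunov directions
of smooth actions, and their use for lattices, are due to Brown,
Rodriguez Hertz and Wang~\cite{BRW1,BRW2}. The averaging of measures and
the use of sumsets in Section~\ref{growth} follow~\cite{BFH1,BFH2}. The
harmonic analysis in Section~\ref{flows} was suggested by Lafforgue's
proof of strong property~(T)~\cite{Laf}.

Section~\ref{simple} treats the case of vanishing exponents, where the
entropy argument can be seen without any normal forms.

\section{Introduction}\label{intro}

Fix a prime $p$, let $\Gamma=\SL_3(\ZZ[1/p])$, and let
$\rho:\Gamma\to\Diff^\infty(M)$ be an action on a closed manifold, not
necessarily connected. We write $\gamma m$ for $\rho(\gamma)m$, and
$u_{ij}(t)$ for elementary matrices. Let $A\cong\ZZ^2$ be the group of
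diagonal matrices in $\Gamma$ whose entries are powers of $p$. The roots
are the functionals $\alpha_{ij}(a)=\log|a_i/a_j|_p$.

The group $\Gamma$ is a lattice in
$G=G_\infty\times G_p=\SL_3(\RR)\times\SL_3(\QQ_p)$. Put
$K=\SL_3(\ZZ_p)$, and let $A_p$ be the copy of $A$ in $G_p$. Identify
$Y=G/\Gamma$ with $\mathcal D\times K$, where $\mathcal D$ is a
fundamental domain for $\SL_3(\ZZ)$ inside a Siegel set. If $y=(h,k)$ and
$gy=(h',k')$, define $\kappa(g,y)\in\Gamma$ by
$g(h,k)=(h',k')\kappa(g,y)$. Then $G$ acts on $Y\times M$ by
$$
g(y,m)=(gy,\kappa(g,y)m),
$$
and $\kappa(k,\cdot)=e$ for $k\in K$. By~\cite{LMR} the word length of
$\gamma$ is $O(1+\log\|\gamma\|_\infty+\log\|\gamma\|_p)$. Since
$\log\|h\|$ is integrable on $\mathcal D$, the word length of
$\kappa(g,\cdot)$ is integrable for each $g\in G$.

Let $\cM$ be the set of probability measures on $Y\times M$ that project
to Haar measure. It is a compact convex subset of the dual of
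$L^1(Y,C(M))$, on which $G$ acts continuously. For $g$-invariant
$\eta\in\cM$ put
$$
\lambda(g,\eta)=\inf_{n\ge1}\frac1n\int\log\max
\bigl(\|Dg^n\|,\|(Dg^n)^{-1}\|\bigr)\,d\eta,
$$
where $D$ is the derivative along $M$. This vanishes exactly when all
fibrewise Lyapunov exponents of $g$ vanish. It is affine and upper
semicontinuous in $\eta$, and is unchanged when $\eta$ is moved by an
element commuting with $g$.

Partitions are measurable and taken modulo null sets, and $\zeta(z)$ is
the atom of $\zeta$ containing $z$. For a transformation $a$ preserving
a probability measure $\mu$, call $\zeta$ \emph{$a$-increasing} if
$a\zeta$ refines $\zeta$. In that case
$H(a^n\zeta|\zeta)=nH(a\zeta|\zeta)\le nh_\mu(a)$. The following
estimate is of the kind used in~\cite{EW,LY}.

\begin{lemma}\label{chain}
Let $\zeta$ be $a$-increasing, and let $\cP$ and $\cQ_n$ be finite
partitions. Suppose that, with probability tending to one uniformly in
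$0\le j<n$, the atom of $a^j\zeta\vee\cQ_n$ lies in one atom of $a^j\cP$.
Then$$
H(a\zeta|\zeta)\le H(a\zeta|\zeta\vee\cP)+\liminf\tfrac1n\log|\cQ_n|.
$$
\end{lemma}

\begin{proof}
By the chain rule,
$$
nH(a\zeta|\zeta)\le\log|\cQ_n|
+\sum_{j<n}H(a^{j+1}\zeta|a^j\zeta\vee\cQ_n).
$$
The $j$th term is at most
$H(a^j\cP|a^j\zeta\vee\cQ_n)+H(a\zeta|\zeta\vee\cP)$, and the first
summand tends to zero uniformly.
\end{proof}

\section{A simple case}\label{simple}

The next result is a case of the invariance principle of Ledrappier and
Avila--Viana~\cite{AV}. We include a proof because our cocycle is
unbounded.

\begin{proposition}\label{zero}
Let $a\in A_p$ preserve $\eta\in\cM$, and suppose $\lambda(a,\eta)=0$.
Then $\eta$ is invariant under the unipotent subgroup $U_a\subset G_p$
contracted by $a$.
\end{proposition}

\begin{proof}
Let $U_0=U_a\cap K$, and let $\zeta$ have atoms $U_0y\times M$. It is
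$a$-increasing, and
$$
H(a\zeta|\zeta)=h:=\log[U_0:aU_0a^{-1}].
$$
For $j\ge0$ the function $\kappa(a^j,\cdot)$ is constant on
$U_0$-orbits. So on each atom of $a^j\zeta$, the map $a^{-j}$ acts on
$M$ by a single diffeomorphism.

Let $\cP$ be a finite partition of $M$ with null boundaries. Let $\cQ_n$
divide $M$ into $O(e^{\epsilon n\dim M})$ sets of diameter at most
$e^{-\epsilon n}$. Along a typical orbit segment of length $n$, the
derivatives of all subsegments and the $C^2$ norms of all single steps
are $e^{o(n)}$. By Taylor's formula and induction on $j\le n$, the image
under $a^{-j}$ of the atom of $\cQ_n$ has diameter at most
$e^{-\epsilon n+o(n)}$. Thus Lemma~\ref{chain} applies, and
$\epsilon\to0$ gives $H(a\zeta|\zeta\vee\cP)=h$.

Refining $\cP$ shows that the partition $\xi$ of $Y\times M$ into
$U_0$-orbits satisfies $H(a^n\xi|\xi)=nh$. This is the largest possible
value, so the conditional measures on $U_0$-orbits are uniform. Hence
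$\eta$ is invariant under $U_0$, and under $\bigcup_na^{-n}U_0a^n=U_a$.
\end{proof}

\section{Stable leaves over a solenoid}\label{leaves}

For non-zero exponents we replace $Y$ by a compact base. Let $U$ be the
group of upper unitriangular $3\times3$ matrices. Put $V=U(\QQ_p)$,
$V_0=U(\ZZ_p)$ and
$$
X=\bigl(U(\RR)\times V\bigr)/U(\ZZ[1/p]),\qquad
\Omega=\bigl(U(\RR)\times V\times M\bigr)/U(\ZZ[1/p]),
$$
where $(g,m)\sim(g\gamma^{-1},\gamma m)$. The group $V$ acts freely on
both spaces by left multiplication, and $A$ acts by
$a[g,m]=[aga^{-1},am]$.

The quotient $\Omega_0=V_0\backslash\Omega$ is a closed manifold. A
Riemannian metric on it gives $V_0$-invariant metrics on the fibres of
$\Omega\to X$. Each $a\in A$ has bounded fibrewise derivatives of all
orders. It also has finite entropy, being a Lipschitz map of a compact
space of finite box dimension.

Fix an ergodic $A$-invariant probability measure $\mu$ on $\Omega$ that
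projects to Haar measure on $X$. Its fibrewise Lyapunov exponents are
linear functionals on $A$. Choose $c\in A$ with $\alpha_{12}(c)<0$ and
$\alpha_{23}(c)<0$, and list as $\chi_1,\dots,\chi_d$, with
multiplicity, the exponents that are negative at $c$. Let $W(z)$ be the
stable manifold of $z$ for $c$ within its fibre. Since
$c^nvc^{-n}\in V_0$ for large $n$, we have $vW(z)=W(vz)$ for $v\in V$.
The sets $VW(z)$ are therefore the classes of an $A$-invariant
equivalence relation, the \emph{stable relation}.

On $E=\RR^d$, give a monomial $x^s$ in the $i$th component of a map or
vector field the \emph{weight} $w=\chi_i-\sum s_j\chi_j$. We choose $c$
so that no non-zero exponent or weight vanishes at $c$; locally this
excludes only finitely many lines. The vector fields with $w(c)<0$ form
a finite-dimensional nilpotent Lie algebra
$\mathfrak n=\bigoplus\mathfrak n_w$. The group $N=\exp\mathfrak n$
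consists of polynomial maps and contains the translations. Let $R$ be the
group of invertible polynomial maps all of whose terms have weight zero.
The diffeomorphisms all of whose terms satisfy $w(c)\le0$ form the group
$N\rtimes R$.

Put $L=V\times N$, with $R$ acting on the second factor by conjugation.
Write $\Delta_a$ for the diagonal map $(e^{\chi_i(a)})$ of $E$, and also
for the automorphism of $L$ that is conjugation by $a$ on $V$ and
multiplication by $e^{w(a)}$ on $\mathfrak n_w$. It commutes with $R$.
For $r\in R$, let $\|r\|$ be the larger of the norms of $\Ad r^{\pm1}$
on $\mathfrak n$.

\begin{proposition}\label{charts}
After discarding a null set, there are measurable cocycles
$\delta(z,z')\in L\rtimes R$ on the stable relation and
$\phi(a,z)\in\Delta_aR$ over $A$, related by
$\phi(a,z)\delta(z,z')=\delta(az,az')\phi(a,z')$, with the following
properties. Write $\pi(z,z')=\delta(z,z')(e)\in L$.
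\begin{enumerate}
\item[(a)] There are continuous maps $\Psi_z:L\to\Omega$ with
$\Psi_z(\pi(z,z'))=z'$ and $\Psi_z(gv)=v^{-1}\Psi_z(g)$ for $v\in V$.
\item[(b)] For some measurable function $C$, every $a\in A$ and almost
every $z$,
$$
\log\|\Delta_a^{-n}\phi(a^n,z)\|\le C(a^nz)+o(|n|).
$$
\item[(c)] There are metrics $d_z$ on $L$, locally bi-Lipschitz to a
fixed left-invariant metric, for which each $\delta(z,z')$ is an
isometry and $\phi(a,z)$ is Lipschitz uniformly in $z$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the stable manifold theorem~\cite{Rue} and the normal form theorem
of Kalinin and Sadovskaya~\cite{KS}, on each $c$-ergodic component. For
any large $q$ they give a measurable family of $C^q$ parametrizations
$\Phi_z:E\to W(z)$ with $\Phi_z(0)=z$, whose derivatives at $0$ respect
the Oseledets splitting, such that
$$
\Phi_{cz}^{-1}c\,\Phi_z=n_zr_z\in N\rtimes R.
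$$
The coefficients of these polynomials grow along orbits at an arbitrarily
small exponential rate. Conjugation by the $r_z$ contracts $N$
exponentially along orbits, so the equation $m_{cz}=n_zr_zm_zr_z^{-1}$
is solved in $N$ by a convergent product over the past. After replacing
$\Phi_z$ by $\Phi_zm_z$, the maps $r(a,z)=\Phi_{az}^{-1}a\,\Phi_z$
satisfy $r(c,z)\in R$.

\emph{Norms.} Fix $l$ larger than the degrees occurring in
$\mathfrak n$, and take $q>l+1$. Given $(v,n)\in L$, push a vector field
in $\mathfrak n$ forward by $v^{-1}\Phi_z$ near $n(0)$. Measure it by
the least norm of the $l$-jet, at the point
$$
\Psi_z(v,n)=v^{-1}\Phi_z(n(0)),
$$
of a local extension to the fibre. Give $\mathfrak n_w$ the quotient
norm modulo $\bigoplus_{w'(c)<w(c)}\mathfrak n_{w'}$, and take the
maximum over $w$. This defines norms $|\cdot|_{z,v,n}$ on $\mathfrak n$
that are continuous in $n$ and depend on $v$ only through $vV_0$.

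Suppose $r(a,\cdot)$ takes values in $R$. The cocycle $\Ad r(a,z)$ on
$\mathfrak n_w$ and its inverse are bounded in these norms, because $a$
acts boundedly on jets. Filter $\mathfrak n_w$ by order of vanishing at
$0$. On the successive quotients the cocycle is the part of weight $w$
of a tensor construction applied to the derivative. So all its exponents
equal $w(a)$, and Oseledets' theorem gives the estimate in (b). In
particular this holds for $a=c$. It also bounds the coefficients of
$\Delta_c^{-n}r(c^n,z)$ and of its inverse, since
$r(x)=\exp(\Ad(r)\partial_x)(0)$ for $r\in R$, where $\partial_x$ is the
constant field $x$.

\emph{Changes of chart.} Let $g$ be a $C^q$ diffeomorphism of $E$. We
claim that $g\in N\rtimes R$ if, along a sequence $n\to\infty$ on which
$C(c^nz)$ and $C(c^nz')$ are bounded, the maps
$$
g_n=r(c^n,z)\,g\,r(c^n,z')^{-1}
$$
are $C^q$ bounded on a fixed ball about $0$.

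Conjugation by $\Delta_c^{-n}$ multiplies a Taylor coefficient of weight
$w$ by $e^{-nw(c)}$. For large $q$ it also makes the remainder
exponentially small. So on a ball of radius $e^{\epsilon n}$, the map
$\Delta_c^{-n}g_n\Delta_c^n$ is exponentially close to a polynomial
whose terms satisfy $w(c)\le0$. This map differs from $g$ by composition
on each side with elements of $R$ of size $e^{o(n)}$. Hence $g$ is a
locally uniform limit of such polynomials, which proves the claim.

The claim applies to $g=r(a,z)$, for which $g_n=r(a,c^nz)$. The
$N$-component of $r(a,z)$ is the conjugate of that of $r(a,c^{-n}z)$ by
$r(c^n,ac^{-n}z)$. This tends to $e$ in probability, so $r(a,z)\in R$.

If $z'\in vW(z)$, the claim also applies to
$g=\Phi_z^{-1}v^{-1}\Phi_{z'}$. Indeed, by the ergodic theorem there are
infinitely many $n$ for which both charts $\Phi_{c^nz}$ and
$\Phi_{c^nz'}$ are uniformly bounded and uniformly immersive on the unit
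ball, and both values of $C$ are bounded. For these $n$ we have
$g_n(0)\to0$ and, eventually, $c^nvc^{-n}\in V_0$. This gives the $C^q$
bound.

Now put $\delta(z,z')=(v^{-1},\Phi_z^{-1}v^{-1}\Phi_{z'})$, and let
$\phi(a,z)$ be conjugation by $(a,r(a,z))$. The cocycle identities, (a)
and (b) follow.

For (c), use the norms $|\cdot|_{z,v,n}$ on left-invariant vector fields
to define a Finsler distance on each $\{v\}\times N$, and put
$$
d_z\bigl((v,n),(v',n')\bigr)=
\min\bigl\{1,\max\bigl(\|v^{-1}v'-1\|_p,\operatorname{dist}(n,n')\bigr)\bigr\}.
$$
Changes of chart are isometries, because $\Ad N$ acts trivially on the
quotients used to define the norms. The Lipschitz bound again comes from
the bounded action on jets.
\end{proof}

The charts $\pi(z,\cdot)$ embed each stable class in a copy of $L$,
which we call its \emph{leaf}. A leaf may contain points not coming from
$\Omega$. Each leaf carries a metric, and $A$ permutes the leaves by
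affine maps. Every $a\ne e$ moves almost every leaf, since $ax\notin Vx$
for almost every $x\in X$.

The rays spanned by the weights of $\mathfrak n$ and by
$\alpha_{12},\alpha_{13},\alpha_{23}$ lie in an open half-plane, and so
are ordered by angle. For an interval $I$ of these rays, let
$L_I=V_I\times N_I$ be the subgroup with weights in $I$. Call the groups
$L_I$, $V_I$ and $N_I$ \emph{admissible}. They are preserved by $R$ and
by all $\Delta_a$, so the left cosets of an admissible group $L'$ divide
each leaf into \emph{$L'$-leaves}. Write $D(a,L')$ for minus the
logarithm of the modulus of $\Delta_a$ on $L'$.

A partition $\zeta$ is \emph{subordinate} to $L'$ if, for almost every
$z$, the atom $\zeta(z)$ lies in the $L'$-leaf of $z$ and contains all
points of $\Omega$ near $z$ in that leaf.

\begin{lemma}\label{pesin}
There is a $c$-increasing partition $\xi$ subordinate to $L$ with
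$H(c\xi|\xi)=h_\mu(c)$.
\end{lemma}

\begin{proof}
The element $c$ induces a smooth covering map $f$ of $\Omega_0$, whose
inverse limit is $(\Omega,c)$. Let $\iota$ embed $\Omega_0$ in the
interior of a Euclidean ball $B$. For small $\epsilon$, the map
$(y,b)\mapsto(f(y),\iota(y)+\epsilon b)$ embeds $\Omega_0\times B$ in
itself, with attractor $\Omega$. By the isotopy extension theorem it
extends to a diffeomorphism of a sphere of large dimension.

Since $f$ covers an expanding map of $U(\RR)/U(\ZZ)$, two points of
$\Omega$ converge exponentially exactly when they are stably equivalent.
Moreover $\Psi_z$ maps a neighbourhood of $e$ into the local stable
manifold. For a $C^2$ diffeomorphism, Ledrappier and
Young~\cite[Cor.~5.3 and Sect.~6]{LY} provide an increasing partition
subordinate to the stable manifolds whose conditional entropy is the
full entropy. Restrict it to $\Omega$.
\end{proof}

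Cutting $\xi$ by $L'$-leaves gives a partition $\xi'$ subordinate to
$L'$. By (b), the atoms of $c^{-n}\xi'$ exhaust the compact subsets of
the leaf. Their conditional measures therefore combine, as usual, into
\emph{leafwise measures} $\nu_z^{L'}$. These are Radon measures on $L'$,
defined up to scalars, equivariant under $\delta$ and $\phi$, and with
$e$ in their support. The conditional measure on an atom of any
subordinate partition is the normalized restriction of $\nu_z^{L'}$.

\section{Entropy geometry}\label{geometry}

Let $L'=T\rtimes S$ with all three groups admissible, and suppose that
$a\in A$ \emph{contracts} $L'$, meaning that all weights of $L'$ are
negative at $a$. In the coordinates $(t,s)\mapsto ts$, the $T$-leaves and
$S$-leaves are the level sets of $s$ and of $t$. Changes of chart and
the maps $\phi$ act on $t$ and $s$ separately. A \emph{box} is a bounded
open subset of an $L'$-leaf that is a product in these coordinates. It
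\emph{cuts} a set that meets both it and its complement.

\begin{lemma}\label{boxes}
There is an $a$-increasing partition $\zeta$ subordinate to $L'$ with
bounded atoms, and a measurable family of disjoint boxes, such that:
\begin{itemize}
\item each box of the family meets $\Omega$ in an atom of $\zeta$;
\item almost every $a$-orbit meets the union $\Omega_*$ of these atoms;
\item for $B$ in the family and $n\ge1$, no box of the family cuts
$a^nB$.
\end{itemize}
\end{lemma}

\begin{proof}
There is an $\epsilon>0$ such that for almost every $z$, and every
compact set $Q$ in its $L'$-leaf,
\begin{equation}\label{shrink}
\operatorname{diam}(a^nQ)\le e^{-2\epsilon n}\quad\text{for all large }n.
\end{equation}
Indeed, Proposition~\ref{charts}(b) gives exponential decay at the times
when $a^nz$ lies in a set on which $C$ and the metrics are uniformly
controlled. The gaps between such times are $o(n)$, and $a$ is uniformly
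Lipschitz.

Choose $r>0$ and a set $\Omega_1$ of positive measure such that, for
$z\in\Omega_1$, the atom $\xi'(z)$ contains all points of $\Omega$ in
the $r$-ball about $z$ in its $L'$-leaf, and $d_z$ is uniformly
comparable with the fixed metric on that ball. In each atom giving
positive mass to $\Omega_1$, measurably select a centre in $\Omega_1$
and in the support of the conditional measure. Distinct centres are at
least $r$ apart.

In the chart at each centre take the box $B_\theta=T_\theta S_\theta$.
Here $T_\theta$ is the product of a fixed small compact open subgroup of
$T\cap V$ with the exponential of the $\theta$-ball in the Lie algebra
of $T\cap N$, and $S_\theta$ is defined likewise. For $\theta<\theta_0$
these boxes lie within $r/4$ of their centres. Let $\vartheta(z)$ be the
infimum of those $\theta$ for which $z$ lies in some $B_\theta$. By
Fubini's theorem we can fix $\theta\in(0,\theta_0)$ with
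$$
\sum_n\mu\bigl(|\vartheta-\theta|<e^{-\epsilon n}\bigr)<\infty.
$$
By~\eqref{shrink} and the Borel--Cantelli lemma, for almost every $z$
and every compact $Q$ in its $L'$-leaf, no box cuts $a^nQ$ once $n$ is
large.

Call $B'$ a successor of $B$ if it cuts $a^nB$ for some $n\ge1$. Almost
every box has finitely many successors. None of them is $B$ itself,
since $a^n$ moves almost every leaf. The boxes form a standard Borel
space, so some member of a countable algebra separating its points
contains a family of boxes of positive measure and none of their
successors. Keep only this family. The third property now holds.

Let $\Omega_*$ be the set of points lying in the remaining boxes. On
$\Omega'=\bigcup_na^n\Omega_*$, put $z'\in\zeta(z)$ if for every
$n\ge0$ the points $a^nz$ and $a^nz'$ lie in the same box or both lie in
none. By the third property, only the times up to the first visit of $z$
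to $\Omega_*$ matter. Boundaries of boxes are null, so $\zeta$ is
subordinate to $L'$, with bounded atoms, and the first property holds.

Finally, $\Omega'$ is invariant and is a union of $L'$-leaves modulo
null sets, because $a^nQ$ lies in a box whenever $n$ is large, $z\in Q$
and $a^nz\in\Omega_*$. Repeat the construction on the complement, and
exhaust $\Omega$ by countably many such sets.
\end{proof}

Define $\h(a,L')=H(a\zeta|\zeta)$, where $\zeta$ is any $a$-increasing
partition subordinate to $L'$. This is finite.

\begin{lemma}\label{linear}
The number $\h(a,L')$ is independent of $\zeta$ and extends to a linear
functional of $a$. For $a$ contracting $L'$,
\begin{equation}\label{ruelle}
0\le\h(a,L')-\h(a,T)\le D(a,S).
\end{equation}
\end{lemma}

\begin{proof}
For any subordinate $\zeta$ and any $b\in A$, put
$$
J(b,z)=\log\frac{\nu_z^{L'}(\zeta(z))}{\nu_z^{L'}((b\zeta)(z))}.
$$
Then $J(bb',z)=J(b,z)+J(b',b^{-1}z)$, and changing $\zeta$ changes $J$ by
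a measurable coboundary. When $\zeta$ is $a$-increasing, $J(a,\cdot)$ is
the information function of $a\zeta$ given $\zeta$. So
$\frac1nJ(a^n,\cdot)$ converges in probability to a limit independent of
$\zeta$. The limit is $A$-invariant, hence equal to the constant
$\h(a,L')$. The cocycle identity gives additivity on the cone of
contracting elements, and so a linear extension.

Select a point in each atom of $\zeta$, and let $s(z)\in S$ be the
$S$-coordinate of $z$ in the chart at that point. The partition
$\zeta\vee s$ is $\zeta$ cut by $T$-leaves, so
$H(a\zeta|\zeta\vee s)=\h(a,T)$. This gives the first inequality.

Given $\epsilon>0$, martingale convergence provides a finite partition
$\cP$, pulled back by $s$ from a partition of $S$ with null boundaries,
such that $H(a\zeta|\zeta\vee\cP)<\h(a,T)+\epsilon$. Let $S_*$ be a
compact neighbourhood of $e$ in $S$, and put
$m=\lceil(1+\epsilon)n\rceil$. Divide a slowly growing compact subset of
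$S$ into $e^{mD(a,S)+o(n)}$ pieces, each inside a left translate of
$\Delta_a^mS_*$. Add the complement and pull back by $s$ to obtain
$\cQ_n$.

Suppose $z'$ is in the atom of $a^j\zeta\vee\cQ_n$ containing $z$, with
$j<n$. For large $n$, the $S$-coordinate of $\pi(z,z')$ lies in
$\Delta_a^mQ_z$, where $Q_z$ is a compact set depending only on $z$.
Since $m-j\ge\epsilon n$, Proposition~\ref{charts}(b) shows that the
$S$-coordinate of $\pi(a^{-j}z,a^{-j}z')$ tends to $e$ in probability,
uniformly in $j$ and $z'$. These two points lie in the same atom of
$\zeta$. So Lemma~\ref{chain} applies, and $\epsilon\to0$ gives the
second inequality.
\end{proof}

\begin{theorem}\label{additive}
For every interval $I$ of rays,
$$
\h(\cdot,L_I)=\sum_{\chi\in I}\h(\cdot,L_\chi)\quad\text{and}\quad
\h(\cdot,N_I)=\sum_{\chi\in I}\h(\cdot,N_\chi).
$$
Moreover, for every ray $\chi$,
\begin{equation}\label{AR}
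\h(c,L_\chi)=D(c,V_\chi)+\h(c,N_\chi).
\end{equation}
\end{theorem}

\begin{proof}
Let $\chi$ be an end of $I$, so that
$L_I=L_{I\setminus\chi}\rtimes L_\chi$. The cone of elements contracting
$L_I$ has a boundary half-line in $\ker\chi$, on which $D(\cdot,L_\chi)$
vanishes. By~\eqref{ruelle},
$\h(\cdot,L_I)-\h(\cdot,L_{I\setminus\chi})$ is a multiple of $\chi$. In
particular so is $\h(\cdot,L_\chi)$.

By induction on $|I|$, the difference between the two sides of the first
formula is a multiple of each end of $I$. If $|I|\ge2$ the ends are
linearly independent, so the difference vanishes. The same proof applies
to $N_I$.

The Haar entropy of $c$ on $X$ is $D(c,V)$. Let $\cB_X$ be the
$\sigma$-algebra of this factor. By Lemma~\ref{pesin} and the classical
Abramov--Rokhlin formula,
$$
\h(c,N)=H(c\xi|\xi\vee\cB_X)\le h_\mu(c|\cB_X)=\h(c,L)-D(c,V).
$$
On the other hand, \eqref{ruelle} gives
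$\h(c,L_\chi)-\h(c,N_\chi)\le D(c,V_\chi)$ for each $\chi$. Summing over
$\chi$ shows that every one of these inequalities is an equality.
\end{proof}

Formula~\eqref{AR} is the counterpart of~\cite[Sect.~2]{EW}. We also need
the equality case of an entropy inequality for partitions into
rectangles, which is a special case of one in~\cite{KRV}.

\begin{theorem}\label{product}
Let $\chi$ be an end of $I$, and put $T=L_{I\setminus\chi}$ and
$S=L_\chi$. For almost every $z$, the measure $\nu_z^{L_I}$ is
proportional to the image of $\nu_z^T\times\nu_z^S$ under
$(t,s)\mapsto ts$.
\end{theorem}

\begin{proof}
Apply Lemma~\ref{boxes} with $a=c$. Let $B$ be a box of the family, with
conditional measure $\nu$ and marginals $\nu_1,\nu_2$. The $k$th return
to $\Omega_*$ under $c^{-1}$ divides $B$, modulo $\nu$, into boxes of the
form $c^nB'$. Call this partition $\Pi_k$, and write its members as
$T_iS_i$, with masses $p_i>0$. By the third property in
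Lemma~\ref{boxes} they are disjoint as subsets of the leaf. Thus
$\sum\nu_1(T_i)\nu_2(S_i)\le1$.

By Kac's formula, the integrals over $\Omega_*$ of $H_\nu(\Pi_k)$,
$H_\nu(\Pi_k|s)$ and $H_\nu(\Pi_k|t)$ are $k\h(c,L_I)$, $k\h(c,T)$ and
$k\h(c,S)$. Jensen's inequality gives
$H_\nu(\Pi_k|t)\le\sum p_i\log(\nu_1(T_i)/p_i)$, and similarly for $s$.
Hence
$$
H_\nu(\Pi_k|t)+H_\nu(\Pi_k|s)-H_\nu(\Pi_k)
\le\sum_ip_i\log\frac{\nu_1(T_i)\nu_2(S_i)}{p_i}\le0.
$$
By Theorem~\ref{additive} the left side has integral zero. Therefore
$p_i=\nu_1(T_i)\nu_2(S_i)$ for all $i$.

The members of $\Pi_k$ shrink to points $\nu$-almost surely, so
$\nu=\nu_1\times\nu_2$. The boxes $c^{-n}B$ exhaust almost every leaf,
so $\nu_z^{L_I}$ is a product. Conditioning on $s$ and on $t$ identifies
its factors as $\nu_z^T$ and $\nu_z^S$.
\end{proof}

\section{Reduction step}\label{reduction}

The difference between $p$-adic and real directions enters through one
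observation.

\begin{lemma}\label{nss}
Let $Z$ be a closed subgroup of $V\times N$. If $(v,n)\in Z$ is close
enough to the identity, then $(v,e)\in Z$.
\end{lemma}

\begin{proof}
The identity component $Z^0$ lies in $N$. Let $N'$ be its normalizer in
$N$. Projection gives a continuous homomorphism from the totally
disconnected group $Z/Z^0$ to the Lie group $N'/Z^0$. The first group has
arbitrarily small open subgroups, and the second has no small subgroups.
So the kernel is open. For $(v,n)$ in its preimage we have
$n\in Z^0\subset Z$.
\end{proof}

\begin{theorem}\label{centre}
Every $A$-invariant probability measure $\mu$ on $\Omega$ that projects
to Haar measure on $X$ is invariant under the centre $u_{13}(\QQ_p)$ of
$V$.
\end{theorem}

\begin{proof}
Haar measure on $X$ is ergodic, so we may assume that $\mu$ is. Let $I$
be the interval with ends $\alpha_{12}$ and $\alpha_{23}$. Write $S_1$
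and $S_2$ for the groups $L_\chi$ at these ends, and $T$ for the group of
the interior rays. Then $T\cap V=u_{13}(\QQ_p)$.

By Theorem~\ref{product}, $\nu_z^{L_I}$ is proportional to the image of
$\nu_z^T\times\nu_z^{S_1}\times\nu_z^{S_2}$ under each of the maps
$$
(t,s_1,s_2)\mapsto ts_1s_2,\qquad
(t,s_1,s_2)\mapsto ts_2s_1=t[s_2,s_1]s_1s_2.
$$
So for almost all $(s_1,s_2)$, right translation by $[s_2,s_1]\in T$
multiplies $\nu_z^T$ by one fixed constant. By continuity this holds
throughout the supports, and $s_1=e$ shows that the constant is one.
Thus these commutators lie in the closed group $Z_z$ of right
translations preserving $\nu_z^T$.

The support of $\nu_z^{S_i}$ contains points outside $N$ arbitrarily
near $e$. Otherwise, by ergodicity, this would fail for almost every
$z$. Take $\zeta$ from Lemma~\ref{boxes} for $S_i$. The atoms of
$c^n\zeta$ shrink to points, so the probability that an atom is carried
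by one $N$-leaf would tend to one. This probability does not depend on
$n$, so $\h(c,S_i)=\h(c,S_i\cap N)$. That contradicts~\eqref{AR}.

Hence $Z_z$ contains elements $(u_{13}(t),n)$ with $t\ne0$ arbitrarily
near the identity. By Lemma~\ref{nss}, $Z_z\cap V$ is a non-trivial
closed subgroup of $u_{13}(\QQ_p)\cong\QQ_p$. It depends equivariantly
on $z$, and $c$ contracts $\QQ_p$. Poincar\'e recurrence excludes the
subgroups $p^k\ZZ_p$, so $Z_z\supset u_{13}(\QQ_p)$.

Let $v\in u_{13}(\QQ_p)$, and let $\xi'$ be $\xi$ cut by $T$-leaves. By
Proposition~\ref{charts}(a), $v$ preserves $\mu$ on the set of $z$ for
which $z$ and $vz$ share an atom of $c^{-n}\xi'$. These sets increase to
a set of full measure.
\end{proof}

We now return to $Y\times M$. Let $P=P_\infty\times P_p\subset G$ be the
group of lower triangular matrices.

\begin{corollary}\label{stiff}
Every $P$-invariant $\eta\in\cM$ is $G_p$-invariant.
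\end{corollary}

\begin{proof}
The conditional measures of $\eta$ on $M$ define a measurable map
$\Theta$ from $P\backslash G$ to probability measures on $M$, with
$\Theta(g\gamma^{-1})=\gamma_*\Theta(g)$. The group $U(\RR)\times V$ is a
conull subset of $P\backslash G$, on which
$\Theta(aga^{-1})=a_*\Theta(g)$ for $a\in A$. So $\Theta$ defines an
$A$-invariant measure on $\Omega$ that projects to Haar measure.

By Theorem~\ref{centre}, for $v\in u_{13}(\QQ_p)$ and almost every
$g\in U(\RR)\times V$ we have $\Theta(gv)=\Theta(vg)=\Theta(g)$. The
elements of $G_p$ whose right action fixes $\Theta$ thus form a closed
non-central subgroup. It is normalized by $\Gamma$, which is dense in
$G_p$, so it equals $G_p$. Hence $\Theta$ does not depend on the
$p$-adic coordinate.
\end{proof}

\section{Applications to growth of derivatives}\label{growth}

\begin{theorem}\label{exponents}
If $a\in A_p$ preserves $\eta\in\cM$, then $\lambda(a,\eta)=0$.
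\end{theorem}

\begin{proof}
We use the following averaging procedure. Suppose $\eta$ is invariant
under a group $S_0$ containing $a$, and an amenable group $S$ normalizes
$S_0$ and commutes with $a$. The $S_0$-invariant measures
$\eta'\in\cM$ with $\lambda(a,\eta')\ge\lambda(a,\eta)$ form a compact
convex $S$-invariant set. So one of them is $S$-invariant.

Suppose $\lambda(a,\eta)>0$. Let $S_1$ be the product of $P_\infty$ with
the diagonal group of $G_p$, and write $U_\alpha$ for the root subgroups
of $G_p$. After averaging, $\eta$ is $S_1$-invariant. Then
$\lambda(\cdot,\eta)$ is a non-zero seminorm on $A_p$, so it vanishes on
the kernel of at most one pair of opposite roots.

Choose a root $\alpha$ on whose kernel the seminorm is non-zero, and
average over $S_1U_\alpha$. Two roots make an angle $\pi/3$ with
$\alpha$, and their root groups commute with $U_\alpha$. The new seminorm
is non-zero on the kernel of one of them, say $\beta$. Averaging over
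$S_1U_\beta$, we may assume that $\eta$ is invariant under
$S_1U_\alpha U_\beta$, still with a non-zero seminorm.

Let $b$ be the generator of $\ker(\alpha-\beta)$ that expands
$U_\alpha U_\beta$. If $\lambda(b,\eta)=0$, then Proposition~\ref{zero}
makes $\eta$ invariant under $U_{-\alpha}U_{-\beta}$, and hence under
$G_p$. If $\lambda(b,\eta)>0$, average over $S_1U_{\alpha-\beta}$. The
result is invariant under a $G_p$-conjugate of $P$, and hence under
$G_p$ by Corollary~\ref{stiff}.

In both cases some $G_p$-invariant measure has a non-zero exponent.
However, by Zimmer's cocycle superrigidity theorem in the form
of~\cite{FM}, a log-integrable real linear cocycle over an ergodic
probability-preserving $G_p$-action is cohomologous to the product of a
continuous representation of $G_p$ and a compact-valued cocycle. Such a
representation is trivial, so all exponents vanish.
\end{proof}

Fix $r\ge1$. Let $\ell(\gamma)$ be the logarithm of the larger of the
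norms of $\rho(\gamma)^{\pm1}$ on the bundle of $r$-jets of functions on
$M$. This is a symmetric subadditive function on $\Gamma$.

\begin{theorem}\label{unipotent}
Uniformly for $t\in p^{-j}\ZZ\cap[-1,1]$, we have
$\ell(u_{13}(t))=o(j)$.
\end{theorem}

\begin{proof}
Let $a=\operatorname{diag}(p^{-1},p^{-1},p^2)\in A_p$. We claim that
\begin{equation}\label{typical}
\int_Y\ell(\kappa(a^n,y))\,dy=o(n).
\end{equation}
Otherwise, for each $n$ and $y$ measurably select a unit jet that is most
expanded by $a^n$, or one that is most contracted, and average along
orbit segments of length $n$. For one of these two choices, a limit is
an $a$-invariant measure on the sphere bundle, over Haar measure, with
non-zero mean logarithmic expansion. Its projection to $Y\times M$ has a
non-zero exponent on jets. These exponents are integer combinations of
the exponents of the derivative, contrary to Theorem~\ref{exponents}.

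The element $\gamma=\kappa(a^n,y)$ lies in $Ka^nK$. Each value is taken
with probability at most $[K:K\cap a^{-n}Ka^n]^{-1}\le p^{-6n}$. It is
bounded as a real matrix when $y$ and $a^ny$ lie in a fixed bounded part
of the fundamental domain. By~\eqref{typical}, there are therefore
$\gg p^{6n}$ elements $\gamma\in\Gamma\cap Ka^nK$ with
$$
\|\gamma\|_\infty=O(1)\quad\text{and}\quad\ell(\gamma)=o(n).
$$
The matrices $p^n\gamma$ and $p^{2n}\gamma^{-1}$ are integral, and
$p^n\gamma$ has rank two modulo $p$. Multiplying by a signed permutation
matrix, we may assume that its first two columns are independent modulo
$p$.

There are $O(p^{3n})$ possible first columns, so $\gg p^{3n}$ of these
elements share one. Fix one of them, $\gamma_0$. For any other,
$h=\gamma^{-1}\gamma_0$ fixes the first basis vector and has bottom row
$(0,t,t')$, where $t,t'\in p^{-3n}\ZZ$ are bounded in $\RR$. Since
$$
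h^{-1}u_{13}(1)h=u_{12}(t)u_{13}(t'),\qquad
[u_{12}(t)u_{13}(t'),u_{23}(1)]=u_{13}(t),
$$
we have $\ell(u_{13}(t))=o(n)$.

Each $t$ arises from $O(1)$ elements $\gamma$. Indeed, modulo $p^{3n}$
the third column of $p^n\gamma_0$ is a $\ZZ_p$-combination of the first
two. So $t$ determines $t'$ modulo $\ZZ$, and hence determines the bottom
row of $\gamma^{-1}$ up to $O(1)$ choices. If $\gamma$ and $\gamma'$
share both this row and the first column, then $\gamma^{-1}\gamma'$ is
upper unitriangular and bounded in $\RR$. It is integral, by the
independence of the first two columns modulo $p$. This leaves $O(1)$
possibilities.

We have found $\gg p^{3n}$ values of $t$. Let $B\subset\ZZ$ be $p^{3n}$
times their difference set, and let $b\asymp p^{3n}$ be its largest
element. The image of $B$ in $\ZZ/b\ZZ$ is symmetric and has density
bounded below. It therefore generates a subgroup of bounded index in a
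bounded number of steps. Correcting by multiples of $b$, we obtain an
integer $q$, independent of $n$, such that $\ell(u_{13}(t))=o(n)$ for
all bounded $t\in qp^{-3n}\ZZ$.

Write $q=p^kq'$ with $p\nmid q'$. Every element of $p^{k-3n}\ZZ$ differs
from an element of $qp^{-3n}\ZZ$ by an integer between $0$ and $q'$. The
theorem follows.
\end{proof}

\section{Extension to the real group}\label{flows}

\begin{proposition}\label{flow}
There is a smooth flow $\sigma_{13}$ on $M$ and an integer $q\ge1$ such
that $\rho(u_{13}(t))=\sigma_{13}(t)$ for all $t\in q\ZZ[1/p]$.
\end{proposition}

\begin{proof}
Let $x(t)$, $y(t)$ and $z(t)$ denote the actions of $u_{12}(t)$,
$u_{23}(t)$ and $u_{13}(t)$ on complex symmetric $2$-tensors. Then
$$
y(b)x(a)=x(a)y(b)z(-ab).
$$
The root groups are conjugate in $\Gamma$. By Theorem~\ref{unipotent},
for bounded parameters in $p^{-2j}\ZZ$ these operators have norm
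$e^{o(j)}$ on every Sobolev space. Call a quantity \emph{negligible} if
it is $O(p^{-kj})$ for every $k$.

Fix a Riemannian metric $m$ and an even, non-negative, non-zero function
$\psi\in C_c^\infty(-\frac12,\frac12)$. For $s$ in a bounded interval put
$$
m_j(s)=p^{-j}\sum_{t\in p^{-j}\ZZ}\psi(t-s)z(t)m.
$$
We show that $m_{j-1}(s)-m_j(s)$ is negligible. Let $i=\lfloor j/2\rfloor$
and write $\mathrm e(t)=\exp(2\pi\sqrt{-1}\,t)$. For integers $\theta$
and $\omega$ define
\begin{align*}
Z_\theta&=p^{-i-j}\sum_{t\in p^{-i-j}\ZZ}\psi(t-s)\,\mathrm e(\theta t)z(t),\\
\Pi_\omega&=p^{-j}\sum_{a\in p^{-j}\ZZ}\psi(a)\,\mathrm e(\omega a)x(a).
\end{align*}
By orthogonality of characters, $m_{j-1}(s)-m_j(s)$ is the sum of
$Z_\theta m$ over those $\theta$ modulo $p^{i+j}$ whose $p$-adic
valuation is $j-1$. Fix such a $\theta$, and any $\omega$.

Let $b\in p^{-i}\ZZ$ with $0<|b|<1$. In
$\Pi_\omega y(b)\Pi_\omega Z_\theta$, the coefficient of $x(a')z(t)y(b)$
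is, up to a phase and the normalizing factors,
$$
\sum_{a\in p^{-j}\ZZ}\psi(a'-a)\psi(a)\psi(t+ab-s)\,\mathrm e(\theta ba).
$$
The number $\theta bp^{-j}$ has distance at least $p^{-i-1}$ from $\ZZ$.
Each summation by parts therefore gains a factor $O(p^{i-j})$. So
\begin{equation}\label{offdiag}
\Pi_\omega y(b)\Pi_\omega Z_\theta m\quad\text{is negligible.}
\end{equation}

Consider the $p^i$ tensors $y(b)\Pi_\omega Z_\theta m$ with
$b\in p^{-i}\ZZ\cap[0,1)$. All their Sobolev norms are at most
$e^{o(j)}$. Some non-trivial combination of them is orthogonal to the
first $p^i-1$ eigensections of the Laplacian. Normalize it so that its
largest coefficient, at $b=b_0$ say, equals one. By Weyl's law it is
negligible in $L^2$. Applying $\Pi_\omega y(-b_0)$ and
using~\eqref{offdiag} shows that $\Pi_\omega^2Z_\theta m$ is negligible.
But
$$
\sum_{\omega\bmod p^j}\Pi_\omega^2=p^{-j}\sum_{a\in p^{-j}\ZZ}\psi(a)^2
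$$
is a scalar bounded away from zero. So $Z_\theta m$ is negligible in
$L^2$, and by interpolation in every Sobolev norm.

Thus $m_j(s)$ converges in $C^\infty$, locally uniformly in $s$ and with
negligible error, to a tensor $m_\infty(s)$. Since
$m_j(s)\ge e^{-o(j)}m$, the limit is a Riemannian metric. It satisfies
$$
z(t)m_\infty(s)=m_\infty(s+t)\quad\text{for }t\in\ZZ[1/p].
$$
Isometries between metrics in a $C^\infty$-compact family form a compact
subset of $\Diff^\infty(M)$. So the closure $\mathcal Z_{13}$ of
$\{(t,\rho(u_{13}(t)))\}$ in $\RR\times\Diff^\infty(M)$ projects properly
onto $\RR$. The kernel $C_{13}$ is a compact abelian group of isometries,
and hence a Lie group. Define $\mathcal Z_{12}$ and $C_{12}$ in the same
way.

For $t\in\ZZ[1/p]$, taking the commutator with $\rho(u_{23}(t))$ gives a
continuous homomorphism $\mathcal Z_{12}\to\mathcal Z_{13}$, which
depends additively on $t$. It restricts to a homomorphism of tori
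$C_{12}^0\to C_{13}^0$. These form a finitely generated free abelian
group, and $\ZZ[1/p]$ is $p$-divisible, so the restriction is trivial.
For $t=1$, however, the map is injective, since on a dense subgroup it
agrees with conjugation by a signed permutation matrix. Hence $C_{12}$
and $C_{13}$ are finite.

The identity component of $\mathcal Z_{13}$ is then the graph of a
continuous homomorphism $\sigma_{13}:\RR\to\Diff^\infty(M)$. This is a
smooth flow~\cite[Ch.~V]{MZ}, and $q=|C_{13}|$ has the required
property.
\end{proof}

\begin{theorem}\label{main}
Let $F$ be a number field with ring of integers $\mathcal O$, and let
$\mathcal O[1/p]\subset\Lambda\subset F$ be a ring. For $n\ge3$ let
$\widetilde G$ be the universal cover of $\SL_n(F\otimes\RR)$, and let
$\widetilde\Gamma$ be the preimage of $\SL_n(\Lambda)$. For every
homomorphism $\rho:\SL_n(\Lambda)\to\Diff^\infty(M)$, there is a smooth
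action $\sigma$ of $\widetilde G$ and an action $\tau$ of
$\widetilde\Gamma$ with finite image, commuting with $\sigma$, such that
$\rho(\gamma)=\sigma(\tilde\gamma)\tau(\tilde\gamma)$ whenever
$\tilde\gamma$ lifts $\gamma$.
\end{theorem}

\begin{proof}
Each group $u_{ij}(\ZZ[1/p])$ lies in a copy of $\SL_3(\ZZ[1/p])$, so
Proposition~\ref{flow} applies to all of them with a common $q$. Take
commutators $u_{ik}(rt)=[u_{ij}(r),u_{jk}(t)]$, with $r$ in a $\ZZ$-basis
of $\mathcal O$. This shows that $\rho\circ u_{ik}$ extends from the
dense subgroup $\mathfrak a=q\mathcal O[1/p]$ to a smooth action
$\sigma_{ik}$ of $F\otimes\RR$. By density, the Steinberg relations hold:
\begin{align*}
[\sigma_{ij}(s),\sigma_{jk}(t)]&=\sigma_{ik}(st)&&(i\ne k),\\
[\sigma_{ij}(s),\sigma_{kl}(t)]&=1&&(j\ne k,\ i\ne l).
\end{align*}

The generating vector fields satisfy the corresponding Lie algebra
relations. For $n\ge3$ these present a perfect central extension of the
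semisimple real Lie algebra $\mathfrak{sl}_n(F\otimes\RR)$, which by
Whitehead's lemma is that algebra itself. As $M$ is compact, the
$\sigma_{ij}$ come from a smooth action $\sigma$ of $\widetilde G$.

Let $r\in\Lambda$. The elements $t\in\mathfrak a$ with
$rt\in\mathfrak a$ are dense in $F\otimes\RR$. So the relations show that
$\rho(u_{ij}(r))$ and $\sigma_{ij}(r)$ conjugate $\sigma_{kl}$ in the
same way whenever $(k,l)\ne(j,i)$. These $\sigma_{kl}$ generate
$\sigma(\widetilde G)$, and the elementary matrices generate
$\SL_n(\Lambda)$ by~\cite{BMS}. Therefore
$\tau(\tilde\gamma)=\sigma(\tilde\gamma)^{-1}\rho(\gamma)$ centralizes
$\sigma(\widetilde G)$, and $\tau$ is a homomorphism.

The kernel of $\tau$ projects to a normal subgroup of $\SL_n(\Lambda)$
containing every $u_{ij}(q)$, and so every $u_{ij}(q\Lambda)$. Such a
subgroup has finite index~\cite{BMS}. The covering group is finite, so
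$\tau$ has finite image.
\end{proof}

Since $M$ may be disconnected, the theorem also covers actions of
finite-index subgroups, by induction of the action.

\begin{corollary}\label{rational}
For $n\ge3$, every homomorphism $\SL_n(\QQ)\to\Diff^\infty(M)$ extends to
a smooth action of $\SL_n(\RR)$.
\end{corollary}

\begin{proof}
The lifted root groups $\tilde u_{ij}(\QQ)$ are divisible, so $\tau$ is
trivial on them. They generate $\widetilde\Gamma$, because
$\bigl(\tilde u_{12}(1)\tilde u_{21}(-1)\tilde u_{12}(1)\bigr)^4$ is the
non-trivial element of the covering group. Hence $\tau$ is trivial, and
$\sigma$ descends to $\SL_n(\RR)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AV} A.~Avila and M.~Viana, Extremal Lyapunov exponents: an
invariance principle and applications, \emph{Invent. Math.} 181 (2010).

\bibitem{BMS} H.~Bass, J.~Milnor and J.-P.~Serre, Solution of the
congruence subgroup problem for $\SL_n$ ($n\ge3$) and $\mathrm{Sp}_{2n}$
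($n\ge2$), \emph{Publ. Math. IH\'ES} 33 (1967).

\bibitem{BFH1} A.~Brown, D.~Fisher and S.~Hurtado, Zimmer's conjecture:
subexponential growth, measure rigidity, and strong property~(T),
\emph{Ann. of Math.} 196 (2022).

\bibitem{BFH2} A.~Brown, D.~Fisher and S.~Hurtado, Zimmer's conjecture
for actions of $\SL(m,\ZZ)$, \emph{Invent. Math.} 221 (2020).

\bibitem{BRW1} A.~Brown, F.~Rodriguez Hertz and Z.~Wang, Invariant
measures and measurable projective factors for actions of higher-rank
lattices on manifolds, \emph{Ann. of Math.} 196 (2022).

\bibitem{BRW2} A.~Brown, F.~Rodriguez Hertz and Z.~Wang, Smooth ergodic
theory of $\ZZ^d$-actions, \emph{J. Mod. Dyn.} 19 (2023).

\bibitem{BRW3} A.~Brown, F.~Rodriguez Hertz and Z.~Wang, Boundary actions
by higher-rank lattices, arXiv:2405.16202.

\bibitem{EK} M.~Einsiedler and A.~Katok, Rigidity of measures: the high
entropy case and non-commuting foliations, \emph{Israel J. Math.} 148
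(2005).

\bibitem{EL} M.~Einsiedler and E.~Lindenstrauss, Joinings of higher rank
torus actions on homogeneous spaces, \emph{Publ. Math. IH\'ES} 129
(2019).

\bibitem{EW} M.~Einsiedler and T.~Ward, Entropy geometry and disjointness
for zero-dimensional algebraic actions, arXiv:math/0211447.

\bibitem{F} D.~Fisher, Groups acting on manifolds: around the Zimmer
program, arXiv:0809.4849.

\bibitem{FM} D.~Fisher and G.~A.~Margulis, Local rigidity for cocycles,
\emph{Surveys in Differential Geometry} VIII (2003).

\bibitem{GC} S.~Gonen Cohen, Actions of lattices in $p$-adic and
$S$-arithmetic groups on manifolds, arXiv:2607.00697.

\bibitem{T} \emph{Groups with Property (T) and the Zimmer program},
preprint, arXiv:2612.17293.

\bibitem{KRV} T.~Kaced, A.~Romashchenko and N.~Vereshchagin, A
conditional information inequality and its combinatorial applications,
\emph{IEEE Trans. Inform. Theory} 64 (2018).

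\bibitem{KS} B.~Kalinin and V.~Sadovskaya, Normal forms for non-uniform
contractions, \emph{J. Mod. Dyn.} 11 (2017).

\bibitem{Laf} V.~Lafforgue, Un renforcement de la propri\'et\'e~(T),
\emph{Duke Math. J.} 143 (2008).

\bibitem{LY} F.~Ledrappier and L.-S.~Young, The metric entropy of
diffeomorphisms, Part~I, \emph{Ann. of Math.} 122 (1985).

\bibitem{LMR} A.~Lubotzky, S.~Mozes and M.~S.~Raghunathan, The word and
Riemannian metrics on lattices of semisimple groups, \emph{Publ. Math.
IH\'ES} 91 (2000).

\bibitem{Mar} G.~A.~Margulis, \emph{Discrete Subgroups of Semisimple Lie
Groups}, Springer, 1991.

\bibitem{MZ} D.~Montgomery and L.~Zippin, \emph{Topological
Transformation Groups}, Interscience, 1955.

\bibitem{RW1} F.~Rodriguez Hertz and Z.~Wang, Real-analytic actions of
lattices in $\SL(n,\RR)$ on compact $n$-manifolds, arXiv:2611.27055.

\bibitem{RW2} F.~Rodriguez Hertz and Z.~Wang, Real-analytic actions of
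higher-rank lattices preserving an ergodic volume, arXiv:2611.27557.

\bibitem{Rue} D.~Ruelle, Ergodic theory of differentiable dynamical
systems, \emph{Publ. Math. IH\'ES} 50 (1979).

\bibitem{WZ} D.~Witte and R.~J.~Zimmer, Actions of semisimple Lie groups
on circle bundles, \emph{Geom. Dedicata} 87 (2001).

\end{thebibliography}

\end{document}
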